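\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\sph}{\mathbf{S}}
\newcommand{\disk}{\mathbf{D}}
\newcommand{\cp}{\mathbf{CP}}
\newcommand{\rp}{\mathbf{RP}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\x}{\times}

\begin{document}

\title[Positive Ricci curvature and cyclic fundamental groups]{Positive Ricci curvature on $5$-manifolds with cyclic fundamental group}
\author{Claude}
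\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed $5$-manifold with fundamental group of order two admits a metric of positive Ricci curvature. So does every closed, orientable $5$-manifold with non-trivial finite cyclic fundamental group and non-spin universal cover. The proofs rest on a Ricci-positive version of Wall's theorem on diffeomorphisms of $4$-manifolds, obtained by moving the fixed points of semi-free circle actions with manifold orbit spaces.
\end{abstract}

\maketitle

A group action is \emph{semi-free} if it is free away from its fixed points. Harvey, Kerin and Shankar \cite{HKS} studied semi-free actions whose orbit spaces are manifolds, with a view to finding metrics of positive curvature on those orbit spaces. The simplest such actions are the free actions of finite groups. Even for an involution, it is usually unknown whether the action preserves any metric of positive Ricci curvature.

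In this article, we answer this question for all free involutions on simply connected $5$-manifolds, and for a large class of free cyclic actions.

\begin{main}\label{A}
Every closed, smooth $5$-manifold with fundamental group $\Z_2$ admits a metric of positive Ricci curvature. Equivalently, every smooth, free involution of a closed, simply connected $5$-manifold preserves such a metric.
\end{main}

Nothing is assumed about orientability, spin structures or homology. These manifolds have been classified under strong hypotheses on $\pi_2$ (see \cite{HS}), and the proof uses no such classification.

\begin{main}\label{B}
Let $M$ be a closed, smooth, orientable $5$-manifold with fundamental group $\Z_k$, $k\geq2$. If the universal cover of $M$ is not spin, then $M$ admits a metric of positive Ricci curvature.
\end{main}

For $k\geq3$ we do not settle the non-orientable case or the case of a spin universal cover. Some restriction on the finite group is necessary, by \cite{KW}.

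Earlier constructions in dimension five, such as \cite{SY91,BG,Re}, mostly concern simply connected manifolds; see the survey in \cite{RT}. The non-simply connected examples come in special families. Among them are circle bundles \cite{GPT}, the four homotopy real projective spaces \cite{GZ}, and connected sums of a lens space with manifolds carrying core metrics \cite{Bu}. We know of no earlier theorem covering all $5$-manifolds with a given non-trivial fundamental group. Since the classes in Theorems \ref{A} and \ref{B} are closed under connected sum with arbitrary simply connected manifolds, the connected-sum question of \cite{RT} has a positive answer for them.

Both theorems are proved by cutting $M$ open to obtain a handlebody, and then deforming the metric on its boundary until it can be glued up again. Call two Ricci-positive metrics \emph{isotopic} if they are joined by a path of such metrics. The deformations come from a relative form of the following refinement of Wall's theorem \cite{Wa}.

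\begin{main}\label{C}
Let $N=\#_m(\sph^2\x\sph^2)$, $m\geq4$, or $N=\#_p\cp^2\#_q\overline{\cp}{}^2$, $p,q\geq6$. There is a Ricci-positive metric $g$ on $N$ such that every automorphism of the intersection form is induced by a diffeomorphism $\varphi$ with $\varphi^*g$ isotopic to $g$.
\end{main}

The closest precedent for Theorem \ref{C} is the analogous statement for $\sph^3\x\sph^3$, due to Bru\`e, Naber and Semola \cite{BNS}. Our metrics on $N$ are built from gravitational instantons, as in the work of Anderson \cite{An} and Sha and Yang \cite{SY91,SY93}. The necks are variants of those of Perelman \cite{Pe}, Colding and Naber \cite{CN} and Burdick \cite{Bu}, and Section \ref{S:B} adapts Perelman's ambient space from \cite{Pe}.

Section \ref{S:tools} collects the geometric tools. Theorem \ref{C} is proved in Section \ref{S:four} and applied to handlebodies in Section \ref{S:fill}. Theorems \ref{A} and \ref{B} are proved in Sections \ref{S:A} and \ref{S:B}. Section \ref{S:ex} contains the examples of involutions needed for Theorem \ref{A}.

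\section{Basic definitions and tools}\label{S:tools}

Manifolds are smooth and compact, and homology has integer coefficients. Second fundamental forms refer to the outward normal. A \emph{doubling metric} on $W$ is the restriction of a reflection-invariant, Ricci-positive metric on the double of $W$.

For a metric $dt^2+g_t$ with shape operator $A=\frac12g_t^{-1}g_t'$, the normal, mixed and tangential parts of the Ricci tensor are
\begin{equation}\label{E:cyl}
-\tr A'-\tr A^2,\qquad \operatorname{div}A-d\tr A,\qquad \Ric_{g_t}-A'-(\tr A)A.
\end{equation}
Let $\omega$ be a connection with curvature $\Theta$ on a circle bundle. For $g+u^2\omega^2$, the horizontal, vertical and mixed parts are
\begin{equation}\label{E:KK}
\Ric_g-\frac{\Hess u}{u}-\frac{u^2}{2}|\iota_{\bullet}\Theta|^2,\qquad -\frac{\Delta u}{u}+\frac{u^2}{2}|\Theta|^2,\qquad \pm\frac{d^*(u^3\Theta)}{2u^2}.
\end{equation}

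We use \emph{Perelman's gluing theorem} \cite{Pe,BWW}. If two Ricci-positive manifolds are glued along isometric boundaries, and the sum of the second fundamental forms is positive definite, then the metric can be smoothed near the seam keeping $\Ric>0$. This can be done in compact families \cite{BWW}. The smoothing is an interpolation in the normal coordinate, with any sufficiently small parameters, so it commutes with local isometries preserving the seam.

The first lemma is standard (compare \cite{BH}).

\begin{lem}\label{L:jet}
Let $g$ be Ricci positive, and let $g'$ be a Ricci-positive metric defined near a closed submanifold $Y$, with the same $1$-jet as $g$ along $Y$. Then $g$ is isotopic to a metric equal to $g'$ near $Y$. The deformation is $C^1$-small, is supported near $Y$ and respects common symmetries.
\end{lem}

\begin{proof}
Let $r$ be the distance to $Y$. Take $g+s\chi(r)(g'-g)$, $s\in[0,1]$, where $\chi$ is a cut-off with small support and $|r\chi'|+|r^2\chi''|$ small. As $g'-g=O(r^2)$, the $2$-jet of this metric is close to that of a convex combination of $g$ and $g'$ at a point of $Y$. Along $Y$, the Ricci tensor of such a combination is the same combination of the Ricci tensors.
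\end{proof}

\begin{lem}\label{L:neck}
Let $g$ be a Ricci-positive metric on a closed manifold, and $Y$ a separating, totally geodesic hypersurface. Let $\gamma_s$, $s\in[0,1]$, be Ricci-positive metrics on $Y$ with $\gamma_0=g|_Y$. Then $g$ is isotopic to a metric equal to $dt^2+f(t)^2\gamma_1$ near $Y$, with $f$ even and $f''<0$. It is invariant under the isometries of $g$ which preserve $Y$ and every $\gamma_s$.
\end{lem}

\begin{proof}
By Lemma \ref{L:jet}, assume that $g=dt^2+\cos^2t\,\gamma_0$ for $|t|\leq a$. Take $a$ so small that $\Ric_{\gamma_s}>2a^2\dim Y$ for all $s$. Replace $[-a,a]$ by a longer interval, and $\cos t$ by an even function $f$ with $f''<0$ and the same germs at the ends. Then $|f'|\leq a$, so $dt^2+f^2\gamma_s$ is Ricci positive for each fixed $s$. For each length the admissible $f$ form a non-empty convex set, so this replacement is an isotopy.

Given $b\geq1$, choose $f$ so that $f=\sqrt{ax/2}$ on a subinterval of $\{t<0\}$, where $x=t+\text{const}$ runs through $[2/a,2e^b/a]$. Let $s(t)$ be even, rising from $0$ to $1$ on this subinterval, with $|xs'|+|x^2s''|=O(1/b)$. Consider $dt^2+f^2\gamma_{\tau s(t)}$ for $\tau\in[0,1]$. By \eqref{E:cyl}, the variation of $s$ changes the normal and tangential Ricci curvatures by $O(1/bx^2)$, and the mixed ones by $O(1/bxf)$. Without it, the normal and tangential curvatures are at least $c/x^2$ and $c/f^2$, with $c>0$ independent of $b$. Since $f\leq x$, all these metrics are Ricci positive for large $b$.
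\end{proof}

\begin{lem}\label{L:flip}
Let $N=N_+\cup_YN_-$ be a closed, oriented $4$-manifold with a Ricci-positive metric $g$. Suppose that $Y$ is totally geodesic, Ricci positive and diffeomorphic to $\sph^3$ or $\rp^3$. Let $\sigma$ be an orientation-preserving isometry with $\sigma(N_+)=N_+$. Then there is a diffeomorphism $\varphi$, equal to $\sigma$ on $N_+$ and to the identity on $N_-$ outside a collar of $Y$, such that $\varphi^*g$ is isotopic to $g$.
\end{lem}

\begin{proof}
Ricci flow \cite{Ha} joins $g|_Y$ to a round metric $\gamma_1$ through $\sigma$-invariant, Ricci-positive metrics. By Lemma \ref{L:neck}, assume that $g=dt^2+f^2\gamma_1$ near $Y$. The orientation-preserving isometry group of $(Y,\gamma_1)$ is connected, so it contains a path $\sigma_s$ from the identity to $\sigma|_Y$. Extend this to an isotopy $\varphi_s$ of $N_-$, supported in a collar and equal to $\mathrm{id}\x\sigma_s$ near $Y$. The metrics $g|_{N_+}\cup\varphi_s^*g|_{N_-}$ are smooth and Ricci positive. They join $g$ to $\varphi^*g$, where $\varphi=\sigma\cup\varphi_1$.
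\end{proof}

\begin{lem}\label{L:mirror}
Let $N=N_+\cup_YN_-$ have a Ricci-positive metric $g$ and an isometric reflection which fixes $Y$ and exchanges $N_\pm$. Let $W_0$ be $N_+\x[0,\pi]$ with $Y\x[0,\pi]$ collapsed to $Y$, so that $\partial W_0=N$. Then $W_0$ has a doubling metric whose boundary metric is isotopic to $g$.
\end{lem}

\begin{proof}
By Lemma \ref{L:jet}, assume that $g=dt^2+\cos^2(Kt)\gamma$ for $|t|\leq a$, with $K$ large and $t\geq0$ on $N_+$. Let $w_0(t)$ equal $\sin t$ near $0$, have $w_0''<0$ on $(0,a)$ and be constant for $t\geq a$. Then $\Hess w_0\leq0$ on $N_+$, and $\Delta w_0<0$ for $0<t<a$. Add a small multiple of a function which vanishes near $Y$ and has negative Laplacian outside $\{t<a/2\}$, and call the result $w$. By \eqref{E:KK}, $g+w^2d\theta^2$ is Ricci positive on $N_+\x S^1$ with the circles over $Y$ collapsed. This is the double of $W_0$, with reflection $\theta\mapsto-\theta$.
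\end{proof}

\section{Semi-free circle actions on $4$-manifolds}\label{S:four}

A \emph{labelled set} is a non-empty finite set $C$ whose elements are \emph{nuts}, with charge $e_i=\pm1$, or \emph{bolts}, with charge $e_i\in\Z$, such that $\sum e_i=0$. The terminology is that of \cite{GH}. For $J\subset C$, put $e_J=\sum_{i\in J}e_i$.

Remove disjoint balls $B_i$, $i\in C$, from $\sph^3$, leaving $\Omega$. Take the circle bundle over $\Omega$ with Euler number $e_i$ over $\partial B_i$. Cap it off by a $4$-ball for each nut and by the associated disk bundle for each bolt. The result $N(C)$ is closed and simply connected. It carries a semi-free circle action with manifold orbit space, fixing a point for each nut and a $2$-sphere $S_i$ for each bolt.

Two nuts of each sign give $\sph^2\x\sph^2$ with the diagonal rotation. Hence replacing a nut by three nuts of the same total charge amounts to a connected sum with $\sph^2\x\sph^2$.

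Orient $N(C)$ so that the action near a positive nut is complex multiplication. Let $\Lambda=\bigoplus\Lambda_i$ be the orthogonal sum of the following unimodular lattices, with distinguished vectors $c_i$:
\begin{align*}
\text{nut:}\quad&\Lambda_i=\Z a_i,&&a_i^2=e_i,&&c_i=e_ia_i;\\
\text{bolt:}\quad&\Lambda_i=\Z a_i\oplus\Z S_i,&&a_i^2=0,\ a_i\cdot S_i=1,\ S_i^2=-e_i,&&c_i=S_i+e_ia_i.
\end{align*}
Put $c_J=\sum_{i\in J}c_i$, so that $c_J^2=e_J$. The lattice $c_C^\perp$ is spanned by the $S_i$ and the $a_i-a_j$.

Send $a_i-a_j$ to the invariant sphere lying over an arc from $B_i$ to $B_j$. Spheres over disjoint arcs meet only at nuts, where they are complex lines up to orientation. Hence the resulting map $c_C^\perp\to H_2(N(C))$ preserves the forms. Now $c_C^\perp/\Z c_C$ is unimodular of rank $\chi(N(C))-2$, so
$$H:=c_C^\perp/\Z c_C\cong H_2(N(C)).$$
Let $H_J$ be the image of $c_C^\perp\cap\bigoplus_{i\in J}\Lambda_i$. It is unimodular if $e_J=\pm1$. If $e_J\neq0$, then $H_J$ and $H_{C\setminus J}$ are rationally orthogonal complements. Let $\sigma_J$ be $-1$ on the first and $+1$ on the second.

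A \emph{datum} for $C$ consists of the following.
\begin{itemize}
\item Disjoint round balls $B_i\subset\sph^3$, of radii $\rho_i$.
\item A closed $2$-form $\Theta$ on $\Omega$ with integral $2\pi e_i$ over $\partial B_i$. Near $\partial B_i$ it is pulled back radially from $\partial B_i$, and it is rotationally invariant there if $i$ is a nut.
\item A function $\psi$ on $\Omega$ with $\Delta\psi<0$, constant on each $\partial B_i$.
\end{itemize}
Any $\psi_0$ with $\Delta\psi_0<0$ can be made constant on $\partial B_i$ by a change near $\partial B_i$: cut it off, and add a large multiple of a radial superharmonic function supported in a collar. This respects symmetries. An isometry $\tau$ of $\sph^3$ which preserves the nuts, the bolts and $\psi$, and has $\tau^*\Theta=\pm\Theta$, is a \emph{symmetry} of the datum. As $\Omega$ is simply connected, it lifts to $N(C)$, commuting with or inverting the circle action.

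\begin{lem}\label{L:model}
Finitely many data for $C$ determine $S^1$-invariant, Ricci-positive metrics on $N(C)$, invariant under the lifts of their symmetries. These metrics are mutually isotopic, under identifications inducing the identity on $H$.
\end{lem}

\begin{proof}
The balls can be shrunk and moved, and the admissible $\Theta$ and $\psi$ form non-empty convex sets. So the data lie on one path. It suffices to construct metrics continuously along this path.

Over $\Omega$, use $g_{\sph^3}+u^2\omega^2$, where $d\omega=\Theta$ and $u=\ve(1+\ve^{3/2}\psi)$. By \eqref{E:KK}, the horizontal Ricci curvature is $2+o(1)$, the vertical one is at least $c\,\ve^{3/2}$, and the mixed one is $O(\ve)$. Thus $\Ric>0$ for small $\ve$. Over $\partial B_i$, the principal curvatures are $-\cot\rho_i$ horizontally and $O(\ve^{3/2})$ vertically.

The caps have the form $dt^2+h(t)^2g_{\sph^2}+u(t)^2\omega^2$. By Perelman's theorem, it suffices to find Ricci-positive caps with $h=\sin\rho_i$ and the given value of $u$ at the boundary, and with
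\begin{equation}\label{E:cap}
h'>\cos\rho_i,\qquad u'/u\geq c\,\ve
\end{equation}
there. We start from the Ricci-flat metrics $dr^2/V+h^2g_{\sph^2}+V\omega^2$ of Taub--NUT and Schwarzschild \cite{GH}. These are given by
$$h^2=r^2-\tfrac1{16},\quad V=\tfrac{4r-1}{4r+1},\quad r\geq\tfrac14,\qquad\text{and}\qquad h=r,\quad V=1-\tfrac1{2r},\quad r\geq\tfrac12,$$
with Euler numbers $\pm1$ and $0$, respectively. In both, $\Hess r\geq0$ and $\Delta r>0$. So a conformal factor $e^{-\delta r}$, with $\delta$ small, makes any compact part Ricci positive. As $r\to\infty$, we have $h'\to1$, $u\to1$ and $u'\sim1/4r^2$.

For a nut, truncate Taub--NUT where $h/u$ has the required value, which is approximately $\sin\rho_i/\ve$. Then perturb and rescale. This gives \eqref{E:cap}.

For bolts, fix a perturbed Schwarzschild metric $dt^2+h^2g_{\sph^2}+w^2d\theta^2$ on $0\leq t\leq t_1$. Take $t_1$ so large that $h'(t_1)>\cos\rho_i$ for all radii on the path. By Lemma \ref{L:jet}, assume that $h=h(0)\cos t$ and $w=\sin t$ for $t\leq t_0$, while $w'>0$ and $h'>-\frac12$ throughout. Truncate at some $T\in[t_0,t_1]$ with $h'(T)>\cos\rho_i$, and scale so that $h(T)=\sin\rho_i$. We take $T=t_1$, except that $T=t_0$ for a datum with $\rho_i=2\pi/3$. On the path, $T$ passes from $t_1$ to $t_0$ while $\rho_i=2\pi/3$.

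Next, replace $w$ by the small multiple $u$ of $w$ with the required boundary value. This does not affect the curvature, but it creates a cone angle at $t=0$. To remove it, alter $u$ on $[0,t_0/2]$ so that it is odd at $0$ with $u'(0)=1$, and $u''\leq-u/2$ (before scaling). For example, round off $\min\{\sin t,\beta\sin(t+\delta)\}$ for small $\delta$, and interpolate back to $u=\beta\sin t$. Such functions form a convex set. As $h'\leq0\leq u'$ on $[0,t_0]$, the Ricci curvature stays above a positive constant independent of $\ve$. Finally, replace $d\theta$ by the pullback of $\omega$ from $\partial B_i$. By \eqref{E:KK}, this changes $\Ric$ by $O(\ve)$. Again \eqref{E:cap} holds.
\end{proof}

For each $C$, we apply Lemma \ref{L:model} simultaneously to the finitely many data used in this article. Let $\mathcal R(C)$ be the resulting isotopy class. Let $\Gamma\subset\Or(H)$ be the group induced by the orientation-preserving diffeomorphisms which preserve $\mathcal R(C)$.

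\begin{lem}\label{L:gens}
The group $\Gamma$ contains $\sigma_J$ whenever $e_J\in\{\pm1,\pm2\}$. It also contains the reflection in $a_i-a_j$ for every nut $i$ and bolt $j$.
\end{lem}

\begin{proof}
In both cases the balls will be centred on a great sphere, and the reflection $\kappa$ in this sphere will be a symmetry with $\kappa^*\Theta=-\Theta$. This last condition is arranged by averaging. The lift $\sigma$ of $\kappa$ preserves the orientation. It reverses each bolt and each sphere over an arc, so it acts on $H$ by $-1$.

For the first claim, place small balls for $J$ in the upper hemisphere and the others in the lower, with one at each pole. Near the equator, let $\Theta$ be the pullback of $\frac12e_J\vol_{\sph^2}$. Obtain $\psi$ from the even function $\psi_0$ of the latitude which solves $\Delta\psi_0=-1$ away from the poles. The preimage $Y$ of the equator is then totally geodesic. It is a Ricci-positive Berger metric on $\sph^3$ or $\rp^3$. The diffeomorphism of Lemma \ref{L:flip} induces $\sigma_J$.

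For the second claim, take $\rho_j=2\pi/3$. Choose a great sphere $\Sigma$ through the centre of $B_j$, orthogonal to the mirror of $\kappa$, which separates $B_i$ from the remaining balls. Let $\Theta$ vanish near $\Sigma$. This is possible because the flux through $\partial B_j$ may be divided arbitrarily between its two halves. Obtain $\psi$ from $\psi_0=-\cos r$, where $r$ is the distance from the centre of $B_j$.

The preimage of $\Sigma$, continued through the cap, is a sphere $Y\cong\sph^3$. It is fixed by a local reflection, hence totally geodesic. Before smoothing, its metric is $dt^2+h^2d\phi^2+u^2d\theta^2$, with $h'\leq0\leq u'$. Both functions are strictly concave, and both derivatives drop at the seam. So $Y$ is Ricci positive on each side of the seam, and remains so after smoothing. The side of $Y$ containing the nut $i$ has Euler characteristic $2$, so its second homology is generated by $a_i-a_j$. Apply Lemma \ref{L:flip}.
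\end{proof}

\begin{thm}\label{T:group}
Suppose either that $C$ has no bolts and $D=\emptyset$, or that $D\subset C$ has charge $\pm1$ and $C\setminus D$ has exactly one bolt. If $C\setminus D$ contains at least five nuts of each sign, then $\Gamma$ contains every isometry of $H$ which is the identity on $H_D$.
\end{thm}

\begin{proof}
For $u$ isotropic and $v\perp u$ of even square, the Eichler transvection
$$t(u,v)x=x+(x\cdot u)v-(x\cdot v)u-\tfrac12v^2(x\cdot u)u$$
is additive in $v$. We use the following facts \cite[Prop.~3.3]{GHS}. Let $I$ be an even lattice containing two orthogonal hyperbolic planes, one of them $U=\langle u,u'\rangle$. Let $\mathcal E(I)$ be generated by the $t(u,v)$ and $t(u',v)$ with $v\perp U$. Then:
\begin{enumerate}
\item[(a)] $\mathcal E(I)$ is the group generated by all $t(w,v)$ with $w\cdot I=\Z$;
\item[(b)] $\Or(I)=\mathcal E(I)\cdot\Or(U^\perp)$;
\item[(c)] primitive vectors $x$ of equal square lie in one $\mathcal E(I)$-orbit if the classes $x/d\in I^*/I$ agree, where $x\cdot I=d\Z$.
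\end{enumerate}

If $J$ and $K$ are disjoint and $e_J=e_K=\pm1$, then $\sigma_{J\cup K}\sigma_J\sigma_K\in\Gamma$ is the reflection in $r=c_J-c_K$. Number the positive nuts outside $D$ as $1,2,\dots$, and the negative ones as $1',2',\dots$. Put $u=a_1-a_{1'}$. If $J$ and $K$ avoid $1$ and $1'$, then $r+u=c_{J\cup\{1,1'\}}-c_K$. The product of the reflections in $r$ and $r+u$ is $t(u,\pm r)$. Taking $J$ and $K$ to be single nuts, and then $J=\{2,2',3\}$ and $K=\{4\}$, we find that
$$t(u,a_i-a_j)\in\Gamma\quad\text{for all nuts }i,j\notin D\cup\{1,1'\}.$$
The analogous statement holds for $u'=a_2-a_{1'}$. Note that $U=\langle u,u'\rangle=H_{\{1,2,1'\}}$ is hyperbolic.

Suppose there are no bolts. Then $H$ is a sum of hyperbolic planes, and $u^\perp$ is spanned by $u$ and these differences. So $\mathcal E(H)\subset\Gamma$. By (a) and repeated use of (b), $\Or(H)$ is generated by $\mathcal E(H)$ and the isometries of the plane $H_{\{3,4,2'\}}$. The latter are generated by $\sigma_{\{3,4,2'\}}$ and $\sigma_{\{3,4\}}$.

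In the second case, call the bolt outside $D$ number $0$. For $0\notin J$ and $e_J=\pm1$, put $b_J=e_Jc_J-a_0$, so that $b_J^2=e_J$. Then $H_D^\perp$ has an orthogonal basis consisting of $b_D$ and the $b_i=a_i-a_0$, for nuts $i\notin D$. The reflection in $c_J-c_K$ exchanges $b_J$ and $b_K$. By Lemma \ref{L:gens}, $\Gamma$ therefore contains all signed permutations of the basis which preserve the form. It also contains the reflection in $b_J$ for $J=\{1,2,1'\}$ and for $J=\{1,2,3,1',2'\}$. Conjugating the transvections above by signed permutations gives $\mathcal E(I)\subset\Gamma$, where $I$ is the even sublattice of $H_D^\perp$.

Let $\phi\in\Or(H_D^\perp)$ and let $b$ be a basis vector. The vectors $2b$ and $2\phi(b)$ satisfy the hypothesis of (c) in $I$. So, modulo $\Gamma$, we may assume that $\phi$ fixes $b$. Repeating this, and using (a), we reduce to an isometry of $\langle b_1,b_2,b_3,b_{1'},b_{2'}\rangle$. By (b), we may assume that it fixes $U$. The complement of $U$ has the basis $b_{\{1,2,1'\}},b_3,b_{2'}$. The group $\Or(2,1;\Z)$ is classically generated by signed permutations and the reflection in $(1,1,-1)$. Here that vector is $b_{\{1,2,3,1',2'\}}$, so all the generators lie in $\Gamma$.
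\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
With $m+1$ nuts of each sign, $N(C)=\#_m(\sph^2\x\sph^2)$. With one bolt, $p$ positive nuts and $q$ negative nuts, $N(C)$ is the equivariant sum of $p$ copies of $\cp^2$ and $q$ copies of $\overline{\cp}{}^2$ along their fixed spheres. Apply Theorem \ref{T:group}, in the second case with $D$ a single nut.
\end{proof}

\section{Fillings}\label{S:fill}

A \emph{filling} of a closed, simply connected $4$-manifold $N$ is a simply connected $W$ with $\partial W=N$ and $H_2(W,N)=0$. By duality, $H_2(W)$ is free and $H_i(W)=0$ for $i\geq3$. The kernel $L(W)$ of the surjection $H_2(N)\to H_2(W)$ is a Lagrangian, that is, $L(W)=L(W)^\perp$.

\begin{lem}\label{L:extend}
If $W$ and $W'$ are fillings, then any diffeomorphism $\partial W\to\partial W'$ taking $L(W)$ to $L(W')$ extends to a diffeomorphism $W\to W'$.
\end{lem}

\begin{proof}
Both inclusions into the glued manifold $W\cup W'$ are isomorphisms on $H_2$. By \cite{Ba}, $W\cup W'$ is a connected sum of $\sph^3$-bundles over $\sph^2$. It bounds the boundary sum $V$ of the associated disk bundles. The inclusions of $W$ and $W'$ into $V$ are homotopy equivalences. The relative $h$-cobordism theorem \cite{Mi} applies to the $6$-manifold $V$.
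\end{proof}

Call $C$ a \emph{double} if $C=C_+\sqcup C_-$, where $C_-$ is a copy of $C_+$ with the charges reversed. Choose a datum as in the first part of the proof of Lemma \ref{L:gens}, with $J=C_+$, but invariant under the equatorial reflection. This reflection lifts to an isometry $\mu$ which fixes the preimage $Y$ of the equator and exchanges the halves $N_\pm$. We call the metric the \emph{mirror metric}.

\begin{prop}\label{P:fill}
Let $C$ be a double such that $C_+$ has at most one bolt. If there is none, put $D=\emptyset$. Otherwise let $D\subset C_-$ have charge $\pm1$ and contain a bolt and a nut. Suppose that $C\setminus D$ has at least five nuts of each sign. If $W$ is a filling of $N(C)$ such that $H_D\to H_2(W)$ is split injective, then $W$ has a doubling metric whose boundary metric lies in $\mathcal R(C)$.
\end{prop}

\begin{proof}
Lemma \ref{L:mirror} gives a filling $W_0$ with such a metric. By Lemma \ref{L:extend}, it suffices to find an element of $\Gamma$ taking $L(W_0)$ to $L(W)$. If $D=\emptyset$, then $H$ is even, all Lagrangians are equivalent under $\Or(H)$, and Theorem \ref{T:group} applies.

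Otherwise, the hypothesis says, by duality, that $L(W)$ projects orthogonally onto $H_D$. So does $L(W_0)$, as it contains $y-\mu_*y$ for all $y\in H_D$. By Theorem \ref{T:group}, it remains to show that $\Or(H_D^\perp)$ is transitive on the Lagrangians $L$ with this property.

Write $L=\{y+s(y):y\in H_D\}\oplus L_0$, where $L_0=L\cap H_D^\perp$ and $s:H_D\to H_D^\perp$ reverses the form. Then $H_D^\perp=s(H_D)\oplus H'$, and $L_0$ is a Lagrangian of the unimodular lattice $H'$. Hence $H'$ has a characteristic vector $l\in L_0$. The lattice $H_D$ is odd, so there is a homomorphism $\lambda:H_D\to\Z$ which is odd on its characteristic vectors. After replacing $s$ by $s+\lambda(\cdot)\,l$, the lattice $H'$ is even. The pair $(H',L_0)$ is then standard, which proves the transitivity.
\end{proof}

Let $Z$ be a properly embedded hypersurface in a $5$-manifold, and let $W$ be the result of cutting along $Z$. Assume that $W$ and $N=\partial W$ are simply connected. Any class $z\in H_2(W)$ is represented by $\Delta\cup\delta$, where $\Delta\subset W$ is a properly embedded disk and $\delta\subset N$ is a small disk lying over the interior of $Z$. Ambient surgery along $\Delta$ replaces $Z$ by its connected sum with an $\sph^2$-bundle over $\sph^2$. This bundle is trivial if and only if $w_2(z)=0$.

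We call this operation the \emph{exchange} along $z$. The new piece $W'$ is obtained by removing a neighbourhood $\nu$ of $\Delta$ from $W$ and attaching it, as a $2$-handle, on the other side of $Z$. Both $W'$ and $N'=\partial W'$ are simply connected.

\begin{lem}\label{L:exchange}
Finitely many exchanges make $W$ a filling, and further exchanges preserve this property. Suppose that $W$ is a filling and that $K\subset H_2(N)$ is unimodular with $K^\perp$ odd. Then finitely many exchanges, each adding $\sph^2\x\sph^2$ to $Z$, make $K\to H_2(W)$ split injective.
\end{lem}

\begin{proof}
By duality and excision,
$$H_2(W',N')\cong H^3(W')\cong H^3(W\setminus\nu)\cong H_2(W,N\cup\nu)=H_2(W,N)/[\Delta].$$
Since $H_2(W)\to H_2(W,N)$ is onto, the first claim follows.

Now let $z$ be the image of $v\in H_2(N)$. A $3$-chain bounded by $\Delta+\delta-v$ is a cycle in $(W,N\cup\nu)$. Intersection with it is a homomorphism on $H_2(W\setminus\nu)$, equal to $y\mapsto\pm y\cdot v$ on $H_2(N)$. It extends to $H_2(W')$, since the $2$-handle only adds a free summand. Homomorphisms defined on $H_2(W)$ carry over to $H_2(W')$ in the same way.

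Take a basis $y_i$ of $K$ and classes $v_j$ with $y_i\cdot v_j=\delta_{ij}$. As $K^\perp$ is odd, the $v_j$ can be chosen with even square, so that $w_2(v_j)=0$. The exchanges along the $v_j$ produce the required splitting.
\end{proof}

\section{Fundamental group of order two}\label{S:A}

\begin{proof}[Proof of Theorem \ref{A}]
Let $X\subset M$ be a hypersurface dual to the generator of $H^1(M;\Z_2)$. By the standard ambient surgeries along arcs and $2$-disks (see \cite{HS}), we may assume that $X$ is connected and $\pi_1(X)\cong\pi_1(M)$. Cutting along $X$ gives a manifold $W$ whose boundary $N$ is the universal cover of $X$. We recover $M$ by identifying points of $N$ under the deck transformation $\iota$. The universal cover of $M$ is $W\cup_\iota W$, so $W$ is simply connected. By Lemma \ref{L:exchange}, assume that $W$ is a filling.

Since $N$ bounds, $X$ has signature zero if it is orientable. By Proposition \ref{P:examples} below, $X$ is then stably diffeomorphic to a quotient $N(C)/\iota$. Here $C$ is a double, $C_+$ has at most one bolt, and $\iota$ is a free isometric involution of a metric $g\in\mathcal R(C)$.

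An exchange along $z=0$ adds $\sph^2\x\sph^2$ to $X$. Replacing a nut and its image under $\iota$ by three nuts each does the same to $N(C)/\iota$. We may therefore assume that $(N,\iota)=(N(C),\iota)$, with as many nuts as we like.

Choose $D$ as in Proposition \ref{P:fill}. If $D\neq\emptyset$, then $H_D^\perp$ is odd, and we apply Lemma \ref{L:exchange} to $K=H_D$. The new summands are accounted for by splitting pairs of nuts outside $D$, which leaves $H_D$ unchanged.

By Proposition \ref{P:fill}, $W$ now has a doubling metric whose boundary metric is isotopic to $g$. Applying Lemma \ref{L:neck} to the double of $W$, we arrange that this metric is $dt^2+f(t)^2g$ near the boundary, with $f$ even. Since $\iota$ is a free isometry of $g$, the metric descends smoothly to $M$.
\end{proof}

\section{Cyclic fundamental groups}\label{S:B}

Fix $k\geq2$. Let $C$ be a double such that $C_+$ has total charge $e>0$ and contains exactly one bolt, of charge $e'$, and at least one nut. The \emph{page} $P=N_+$ is simply connected and non-spin, with signature $e-e'-1$. Its boundary $Y$ is the circle bundle over $\sph^2$ with Euler number $e$.

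The group $\Z_k\subset S^1$ acts on $P$ and on $\disk^2$, and the diagonal action on $\partial(P\x\disk^2)$ is free. Put
$$M(P)=\big(P\x S^1\cup Y\x\disk^2\big)/\Z_k,\qquad U=(Y\x\disk^2)/\Z_k,\qquad B=Y/\Z_k\subset U.$$
The complement of $U$ fibres over the circle with fibre $P$, so it has fundamental group $\Z$. Removing $P\x[-\theta_0,\theta_0]$ from $M(P)$, where $\theta_0<\pi/k$, leaves
$$E(P)=U\cup(P\x[0,1]),\qquad\partial E(P)=N(C).$$
Theorem \ref{B} follows from Propositions \ref{P:fill}, \ref{P:top} and \ref{P:geo}.

\begin{prop}\label{P:top}
If $M$ is as in Theorem \ref{B}, then $M=E(P)\cup W$ for some $C$ and $W$ satisfying the hypotheses of Proposition \ref{P:fill}.
\end{prop}

\begin{proof}
We first embed $U$ in $M$. There is an $S^1$-map $Y\to\sph^3$ of degree $e$, and it extends to an $S^1$-map $P\to\disk^4$. So $M(P)$ represents $e$ times the class of a lens space in $H_5(B\Z_k)\cong\Z_k$. Choose $e$ so that this is the class of $M$.

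By the Atiyah--Hirzebruch spectral sequence, the kernel of $\Omega_5^{SO}(B\Z_k)\to H_5(B\Z_k)$ is generated by $S^1\x\cp^2$ and the Wu manifold. Add copies of the first to $M(P)$ along circles generating $\pi_1(M(P)\setminus B)$, and copies of the second by connected sum. This gives a manifold $M_1\supset U$, bordant to $M$ over $B\Z_k$, with $\pi_1(M_1\setminus B)=\Z$.

The map $M\to BSO\x B\Z_k$ is $2$-connected, because the universal cover of $M$ is not spin. So the bordism can be made $2$-connected relative to $M$, with fundamental group $\Z_k$. By \cite{Wa71}, it is then built on $M_1$ from handles of index $2$ and $3$. The $2$-handles are attached along null-homotopic circles, which we move into a ball away from $B$.

The attaching spheres of the $3$-handles have intersection number zero with $B$, since $B$ is dual to a torsion class. Pair off the intersection points on each sphere. As $\pi_1(B)\to\Z_k$ is onto, the Whitney circles can be chosen null-homotopic. When pushed off $B$, such a circle is a multiple of the meridian in $\pi_1=\Z$. Rotating the push-off about $B$, along the arc lying in $B$, makes it trivial there. It then bounds an embedded disk missing $B$ and the spheres, and the Whitney trick \cite[\S6]{Mi} moves the spheres off $B$. Hence $U\subset M$ and $\pi_1(M\setminus B)=\Z$. The same argument shows that $\pi_2(M\setminus B)\to\pi_2(M)$ is onto.

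The fibration $\partial U\to S^1$ extends over the exterior of $U$ to a map which is an isomorphism on $\pi_1$. By ambient surgery, a regular fibre $Z$, with $\partial Z=Y$, can be made connected and simply connected. Cutting the exterior along $Z$ gives a simply connected $W$ whose boundary is the double of $Z$. The translates of $H_2(W)$ generate $\pi_2(M\setminus B)$, so $W$ is not spin. By exchanges, we make $Z$ non-spin and $W$ a filling.

Choose $e'$ so that $P$ and $Z$ have the same signature. Simply connected, non-spin $4$-manifolds with the same oriented boundary and signature are stably diffeomorphic relative to the boundary \cite[Thm~2]{Kr}. After further exchanges and splittings of nuts, we have $Z=P$, with as many nuts as we like. Thus $M=E(P)\cup W$. Finally, choose $D$ and apply Lemma \ref{L:exchange} to $H_D$, as in Section \ref{S:A}.
\end{proof}

The next lemma is the neck of \cite{Pe,CN}, in the form that we need.

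\begin{lem}\label{L:vol}
Let $W^5$ be Ricci positive, with boundary metric $\gamma_0$ and principal curvatures at least $m_0>0$. Let $\gamma_s$ be a path of metrics on $\partial W$ with $\Ric_{\gamma_s}\geq3\kappa_s^2$. Suppose that $v>0$ satisfies $m_0^4\vol\gamma_0>v$ and $\kappa_s^4\vol\gamma_s>v$ for all $s$. Then $W$ has a Ricci-positive metric with boundary metric $\gamma_1$ and principal curvatures at least $m_1>0$, where $m_1^4\vol\gamma_1>v$.
\end{lem}

\begin{proof}
Rescale all $\gamma_s$ to have volume $v'$, slightly larger than $v$. Then $m_0>1$ and $\Ric_{\gamma_s}>3$. By Moser's theorem, assume that the $\gamma_s$ have the same volume form.

Choose $\ve>0$ with $(1-\ve)^4v'>v$. For $r\geq3$, consider $dr^2+h(r)^2\gamma_{s(r)}$, where $h(3)=3$ and $h'=1-\ve+\ve/\log r$. Let $s$ be a fixed smooth step function of $\delta(\log\log r-\log\log3)$. The trace-free part of the shape operator is $O(\delta/r\log r)$, and its trace is $4h'/h$. By \eqref{E:cyl}, the normal Ricci curvature is at least $(4\ve-O(\delta^2))/r^2\log^2r$. The tangential one is at least $(c-O(\delta))/r^2$, and the mixed one is $O(\delta/r^2\log r)$. So $\Ric>0$ for small $\delta$.

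Since $h'<1<m_0$, Perelman's theorem glues this neck to a rescaling of $W$. Stop once $s=1$, and rescale. As $h'>1-\ve$, the claim follows.
\end{proof}

\begin{prop}\label{P:geo}
If $W$ has a doubling metric whose boundary metric lies in $\mathcal R(C)$, then $E(P)\cup W$ admits a metric of positive Ricci curvature.
\end{prop}

\begin{proof}
The metrics and the hypersurface constructed below are $C^1$ and piecewise smooth. The curvatures that we estimate are affine in the second derivatives of the functions involved. Mollifying these functions therefore changes the bounds arbitrarily little, and this will be understood.

The mirror metric $g$ induces a Ricci-positive Berger metric $\gamma$ on $Y$. By Lemma \ref{L:jet}, assume that $g=dt^2+\cos^2t\,\gamma$ near $Y$. By Lemma \ref{L:neck}, and after removing a thin collar, $W$ has a Ricci-positive metric with boundary metric $g$ and principal curvatures at least some $m_0>0$. Fix $R<\pi/k$.

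\emph{Stretching the boundary.} For small $\eta>0$, let $P_\eta\subset P$ be bounded by the slice where the warping function has slope $\eta$ and value $f_*=\sqrt{1-\eta^2}$. For $\ell\geq1$, join two copies of $P_\eta$ in a $C^1$ fashion by the neck
$$dt^2+A^2\cos^2(t/\ell)\,\gamma,\qquad A^2=f_*^2+\eta^2\ell^2.$$
This gives metrics $g_\ell$ on $N(C)$ with $g_1=g$. With $s=\eta\ell/A$, the volume of the neck is
$$2\eta^3\ell^4\big(s^{-2}-\tfrac13\big)\vol\gamma\ \geq\ v_\eta\ell^4,\qquad v_\eta:=\tfrac43\eta^3\vol\gamma.$$
Moreover, $\ell^{-4}\vol g_\ell\to v_\eta$ as $\ell\to\infty$.

There is an $\ell_1$, independent of small $\eta$, such that $\Ric_{g_\ell}\geq3/\ell^2$ for $\ell\geq\ell_1$. For $\ell\leq\ell_1$, the Ricci curvature and the volume are bounded below independently of $\eta$. So we can fix $\eta$ so small that Lemma \ref{L:vol} applies to the path $g_\ell$, with $v=v_\eta\cos^2R$. For all large $\ell$, it follows that $W$ has a Ricci-positive metric with boundary metric $g_\ell$ and principal curvatures greater than $\cos R/\ell$.

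\emph{The ambient metric.} Put $\lambda=\ell/\sin R$. On the hemisphere of radius $\lambda$, let $r$ be the distance from the equator, $\theta$ the longitude and $z=\sin(r/\lambda)$. Define $r_*$ by $\tan(r_*/\lambda)=f_*/(\eta\lambda\sin^2R)$, and let $z_*$ be the corresponding value of $z$. Note that $r_*$ stays bounded as $\ell\to\infty$. On $\{r\geq r_*\}\x Y$, take the metric
$$dr^2+\lambda^2\cos^2(r/\lambda)\,d\theta^2+f^2\gamma,\qquad f=\frac{f_*\,(z-z_*\cos^2R)}{z_*\sin^2R}.$$
At $r_*$ we have $f=f_*$ and $f'=\eta$. The function $f$ is concave on the hemisphere and $|\nabla f|\leq\eta$, so this metric is Ricci positive.

Fix an $S^1$-invariant function $\xi$ on $P_\eta$ with $\Delta\xi>0$, equal near the boundary to minus the distance from it. It exists, by the argument in Lemma \ref{L:mirror}, because the boundary is strictly convex. On $P_\eta\x S^1$, take $g+w^2d\theta^2$ with
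$$w=\lambda\cos(r_*/\lambda)-\sin(r_*/\lambda)\,\xi.$$
Then $\Delta w<0$ and $\Hess w/w=O(\lambda^{-2})$, so $\Ric>0$ for large $\ell$. The two pieces fit together in a $C^1$ fashion and are $\Z_k$-invariant. They define a Ricci-positive metric on $M(P)$.

\emph{The hypersurface.} Consider the circle of angular radius $R$ on the hemisphere, centred on $\theta=0$ at height $z_c=z_*\cos R$. It is tangent to two meridians $\theta=\pm\theta_0$ at height $z_*$, and $\theta_0<\pi/k$ for large $\ell$. Remove from $M(P)$ the part of its interior above $z_*$, times $Y$, together with $P_\eta\x(-\theta_0,\theta_0)$. What remains is $E(P)$.

In terms of arclength $t$ along the circle,
$$z=z_c\cos R+\sqrt{1-z_c^2}\,\sin R\cos(t/\ell).$$
As $z_c\cos R=z_*\cos^2R$, the function $f$ is a multiple of $\cos(t/\ell)$ on the circle. It has value $f_*$ and slope $\eta$ at the points of tangency. Thus the metric induced on $\partial E(P)$ is $g_\ell$.

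The two copies of $P_\eta$ are totally geodesic. The circle has geodesic curvature $\cot R/\lambda=\cos R/\ell$. The derivative of $f$ along its outward normal satisfies
$$\frac{\partial_\nu f}{f}=\frac1\lambda\Big(\cot R-\frac{z_c\sin R}{z-z_c\cos R}\Big)\leq\frac{\cos R}{\ell}.$$
So the principal curvatures of $\partial E(P)$ are at least $-\cos R/\ell$. Perelman's theorem glues $W$ to $E(P)$.
\end{proof}

\section{Examples}\label{S:ex}

It remains to construct the involutions used in Section \ref{S:A}. Recall the stable classification of closed, smooth $4$-manifolds $X$ with $\pi_1(X)=\Z_2$; see \cite[Thm~C]{Kr} and \cite{HK,HKT}. Let $x$ generate $H^1(X;\Z_2)$. There are three \emph{types}: $w_2=0$, $w_2=x^2$, and non-spin universal cover. Up to connected sum with copies of $\sph^2\x\sph^2$, the manifold $X$ is determined by its orientability, its type and the following invariants:
\begin{itemize}
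\item the signature, if $X$ is orientable;
\item the class in $\Omega_4^{\mathrm{Pin}^+}\cong\Z_{16}$, up to sign, if $X$ is non-orientable with $w_2=0$;
\item nothing further, if $X$ is non-orientable with $w_2=x^2$;
\item $w_1^4$ and $\chi$ modulo $2$, if $X$ is non-orientable with non-spin universal cover.
\end{itemize}
The group $\Omega_4^{\mathrm{Pin}^+}$ is generated by $\rp^4$.

\begin{example}\label{X:inv}
Let $\tau_j\in\Or(4)$ be the diagonal involution with $j$ entries equal to $-1$.

For $j=1$, take the mirror metric of any double. Let $\iota$ be the composition of $\mu$ with the half-turn $-1\in S^1$.

For $j=2,3,4$, let $C_+$ consist of equally many positive and negative nuts, and possibly one bolt of charge $0$. Place it in a small ball disjoint from its image under $\tau_j$, and place a copy in that image. The resulting set $C$ is a double. Choose $\Theta$ and $\psi$ invariant under $\tau_j$, with $\Theta$ supported in these two balls. Outside them the bundle is trivial, and we let $\iota$ be the lift equal to $\tau_j\x(-1)$ there.

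In each case, $\iota$ is a free, isometric involution. Put $X=N(C)/\iota$, which is orientable if and only if $j$ is even. In that case its signature is zero, since this is true of $N(C)$. If there are bolts and nuts, then $N(C)$ is not spin.

If there are no bolts, then away from finitely many points $TX\oplus\R$ is the sum of a trivial bundle and $j$ copies of the non-trivial flat line bundle. So $(w_1,w_2)$ equals $(x,0)$, $(0,x^2)$, $(x,x^2)$ and $(0,0)$ for $j=1,2,3,4$, respectively.
\end{example}

\begin{prop}\label{P:examples}
Let $X$ be a closed $4$-manifold with $\pi_1(X)=\Z_2$, of signature zero if it is orientable. Then $X$ is stably diffeomorphic to a manifold from Example \ref{X:inv} in which $C_+$ has at least one nut and at most one bolt.
\end{prop}

\begin{proof}
The cases $j=2,3,4$ provide all three orientable types, and the non-orientable type with $w_2=x^2$. For the rest take $j=1$, and let $C_+$ have total charge $e>0$.

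Suppose that $C_+$ has one bolt, of charge $e'$. Then $\chi(X)\equiv e-e'$ modulo $2$. The class $w_1=x$ is dual to the lens space $Y/\iota=L(2e,1)$, so $w_1^4[X]=x^3[L(2e,1)]\equiv e$. All four pairs of invariants occur.

Finally, let $C_+$ consist of $e$ positive nuts. The involution extends to $W_0$ as $(p,\theta)\mapsto(-p,\pi-\theta)$, and its fixed points are the $e$ nuts in the page $\theta=\pi/2$. Removing balls about them and passing to the quotient gives a bordism from $X$ to $e$ copies of $\rp^4$. The universal cover of this bordism is spin and $w_2(\rp^4)=0$, so it has a $\mathrm{Pin}^+$ structure.

Such a structure corresponds to a lift of $\iota$ to the pin bundle of the spin manifold $W_0$. This lift is a product of two factors. The first is obtained by lifting the flow of the circle action for time $\pi$. The second lifts the reflection in the middle page. As that page is connected, it is given there by the unit normal vector with a constant sign. So the lift looks the same near all the positive nuts, and the $e$ copies of $\rp^4$ represent the same generator. Hence $X$ represents $\pm e\in\Z_{16}$, and every class occurs.
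\end{proof}

\begin{thebibliography}{99}
\bibitem{An} M.~T.~Anderson, \emph{Short geodesics and gravitational instantons}, J. Differential Geom. 31 (1990).
\bibitem{BH} C.~B\"ar and B.~Hanke, \emph{Local flexibility for open partial differential relations}, Comm. Pure Appl. Math. 75 (2022).
\bibitem{Ba} D.~Barden, \emph{Simply connected five-manifolds}, Ann. of Math. 82 (1965).
\bibitem{BWW} B.~Botvinnik, M.~Walsh and D.~Wraith, \emph{Homotopy groups of the observer moduli space of Ricci positive metrics}, Geom. Topol. 23 (2019).
\bibitem{BG} C.~Boyer and K.~Galicki, \emph{Rational homology $5$-spheres with positive Ricci curvature}, Math. Res. Lett. 9 (2002).
\bibitem{BNS} E.~Bru\`e, A.~Naber and D.~Semola, \emph{Fundamental groups and the Milnor conjecture}, arXiv:2303.15347.
\bibitem{Bu} B.~L.~Burdick, \emph{Ricci-positive metrics on connected sums of products with arbitrarily many spheres}, arXiv:1811.11906.
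\bibitem{CN} T.~Colding and A.~Naber, \emph{Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications}, Geom. Funct. Anal. 23 (2013).
\bibitem{GH} G.~Gibbons and S.~Hawking, \emph{Classification of gravitational instanton symmetries}, Comm. Math. Phys. 66 (1979).
\bibitem{GPT} P.~Gilkey, J.~Park and W.~Tuschmann, \emph{Invariant metrics of positive Ricci curvature on principal bundles}, Math. Z. 227 (1998).
\bibitem{GHS} V.~Gritsenko, K.~Hulek and G.~Sankaran, \emph{Abelianisation of orthogonal groups and the fundamental group of modular varieties}, J. Algebra 322 (2009).
\bibitem{GZ} K.~Grove and W.~Ziller, \emph{Curvature and symmetry of Milnor spheres}, Ann. of Math. 152 (2000).
\bibitem{HK} I.~Hambleton and M.~Kreck, \emph{Smooth structures on algebraic surfaces with cyclic fundamental group}, Invent. Math. 91 (1988).
\bibitem{HKT} I.~Hambleton, M.~Kreck and P.~Teichner, \emph{Nonorientable $4$-manifolds with fundamental group of order $2$}, Trans. Amer. Math. Soc. 344 (1994).
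\bibitem{HS} I.~Hambleton and Y.~Su, \emph{On certain $5$-manifolds with fundamental group of order $2$}, Q. J. Math. 64 (2013).
\bibitem{Ha} R.~Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).
\bibitem{HKS} J.~Harvey, M.~Kerin and K.~Shankar, \emph{Semi-free actions with manifold orbit spaces}, arXiv:1805.03113.
\bibitem{KW} V.~Kapovitch and B.~Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.
\bibitem{Kr} M.~Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999).
\bibitem{Mi} J.~Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton University Press, 1965.
\bibitem{Pe} G.~Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in Comparison Geometry, MSRI Publ. 30 (1997).
\bibitem{Re} P.~Reiser, \emph{Positive Ricci curvature on connected sums of fibre bundles}, arXiv:2406.02274.
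\bibitem{RT} P.~Reiser and F.~Tripaldi, \emph{Surgery and positive Bakry--\'Emery Ricci curvature}, arXiv:2410.18859.
\bibitem{SY91} J.-P.~Sha and D.~Yang, \emph{Positive Ricci curvature on the connected sums of $S^n\times S^m$}, J. Differential Geom. 33 (1991).
\bibitem{SY93} J.-P.~Sha and D.~Yang, \emph{Positive Ricci curvature on compact simply connected $4$-manifolds}, Proc. Sympos. Pure Math. 54, Part 3 (1993).
\bibitem{Wa} C.~T.~C.~Wall, \emph{Diffeomorphisms of $4$-manifolds}, J. London Math. Soc. 39 (1964).
\bibitem{Wa71} C.~T.~C.~Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. (2) 3 (1971).
\end{thebibliography}

\end{document}
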